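\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{coro*}{Corollary}

\newcommand{\F}{\mathscr F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\UO}{\mathrm U(V_{\mathcal O})}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Arithmeticity of the holonomy in positive genus]{Moduli spaces of flat surfaces of positive genus have arithmetic holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Flat surfaces with given cone angles and linear holonomy of finite order $k\geq3$ form the strata of primitive $k$-differentials. Veech endowed these spaces with geometric structures whose holonomy lies in a unitary group $\mathrm{PU}(p,q)$. We determine this holonomy up to finite index, for every connected component in every positive genus, as soon as $p+q\geq 3$: it is the integral unitary group over $\Z[e^{2i\pi/k}]$. It is therefore an arithmetic lattice if $k=3,4,6$, and it is dense in $\mathrm{PU}(p,q)$ for every other $k$. For flat tori with at least three cone points, this answers the discreteness question of Ghazouani and Pirio and shows that their moduli spaces produce no non-arithmetic lattice.
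\end{abstract}

\maketitle

\section{\bf INTRODUCTION}

In the whole paper $k\geq3$ is an integer and $\zeta=e^{2i\pi/k}$. We write $\mu_k$ for the group generated by $\zeta$, and we set $K=\Q(\zeta)$, $K_+=K\cap\mathbb R$ and $\mathcal O=\Z[\zeta]$.
\begin{center}$\star$\end{center}

Flat spheres with prescribed cone angles less than $2\pi$ form a complex hyperbolic manifold, by the work of Deligne and Mostow \cite{DM} and of Thurston \cite{Th}. For rational angles, its holonomy group is contained in an integral unitary group over a cyclotomic field. In the most interesting cases it has infinite index there, and is a non-arithmetic lattice of $\mathrm{PU}(1,n-3)$.

Veech \cite{Vee} showed that similar structures exist in every genus, once the linear holonomy of the flat surfaces is prescribed as well. They are in general modelled on an indefinite complex hyperbolic space. Ghazouani and Pirio \cite{GP1,GP2} studied the tori for which the model is the ball. They proved that the holonomy is an arithmetic lattice when the linear holonomy has order $3$, $4$ or $6$. They asked in which other cases it is a lattice, and whether new non-arithmetic lattices can be found this way (\cite[\S1 and Question 1]{GP1}, \cite[\S1.1]{GP2}). We treat the general problem behind these questions: {\it what is the holonomy group of Veech's structure in positive genus?}
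\medskip

Let $m_1,\dots,m_n$ be non-zero integers greater than $-k$, with sum $k(2g-2)$. Consider the flat surfaces of genus $g$ with cone angles $2\pi(1+m_i/k)$ whose linear holonomy $\rho$ has image exactly $\mu_k$. We call {\bf leaf} a connected component $\F$ of the locus that they form in $\mathscr M_{g,n}$. Equivalently, $\F$ is a component of the projectivised stratum of primitive $k$-differentials with {\bf signature} $(m_1,\dots,m_n)$. Its dimension is $2g-3+n$. The cone point $p_i$ is {\bf integral} if $k$ divides its order $m_i$, and $r$ denotes the number of non-integral points.

The periods of a surface of $\F$ form a linear functional on a twisted homology group $V$. This is a $K$-vector space of dimension
$$d=2g-2+r,$$
with a skew-Hermitian form and a lattice $V_{\mathcal O}$. The area is a Hermitian form in the periods, of signature
\begin{equation}\label{sig}
(p,q)=\Big(g-1+\sum_i\{-m_i/k\}\,,\ g-1+\sum_i\{m_i/k\}\Big),
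\end{equation}
where $\{\cdot\}$ is the fractional part. Transport along loops of $\F$ gives a subgroup $\Gamma(\F)$ of the group $\UO$ of isometries of $V_{\mathcal O}$. Its image in $\mathrm{PU}(p,q)$ is the holonomy group of Veech's structure. It is also the monodromy of the canonical cyclic covers on the eigenspace containing the tautological $1$-form.

\begin{thm*}
Let $\F$ be any leaf with $g\geq1$ and $d\geq3$. Then $\Gamma(\F)$ has finite index in $\UO$.
\end{thm*}

\begin{coro*}
Let $\F$ be as in the Theorem.
\begin{enumerate}
\item If $k\in\{3,4,6\}$, the holonomy of $\F$ is an arithmetic lattice of $\mathrm{PU}(p,q)$.
\item For all other $k$, the holonomy is dense in $\mathrm{PU}(p,q)$. Moreover, every functional of positive area on $V$ is the period class of a marked surface of $\F$.
\end{enumerate}
\end{coro*}

In particular, in complex dimension at least two, the lattices exhibited in \cite[\S11.3]{GP1} by means of the condition $k\in\{3,4,6\}$ are the only discrete groups arising from leaves of flat tori. (The datum $6\theta/2\pi=(11,5,5,3)$ meets this condition and should be added to their Table 1.)

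The assumption $d\geq3$ leaves out only $(g,r)=(1,2)$ and $(g,r)=(2,0)$, which we do not treat. When no point is integral, as in \cite{GP1}, the sole exception is that of tori with two cone points, and there the statement is false. For instance, for $k=5$ and signature $(2,-2)$, the quotient by the elliptic involution is a sphere with weights $\frac1{10}(5,5,3,7)$. The holonomy is then commensurable with the discrete triangle group $(5,5,\infty)$.

\subsection{Organisation of the paper}
{\bf Section \ref{S:hom}} gathers facts on twisted homology and Hodge theory. {\bf Section \ref{S:alg}} reduces arithmeticity to finding enough unipotent elements in the stabiliser of one isotropic vector. {\bf Section \ref{S:surg}} describes two surgeries and disposes of hyperelliptic leaves.

{\bf Section \ref{S:one}} deals with tori. For most leaves we show that $\Gamma(\F)$ has finite index in the image of the whole stabiliser of $\rho$ in the mapping class group. The required unipotent elements then come from the non-vanishing of Dirichlet $L$-functions at $s=2$.

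{\bf Section \ref{S:high}} is an induction on the genus. Its mechanism is that the loop around a suitable Devil's surgery multiplies an isotropic vector by a primitive $k$-th root of unity. Commutators with this element are unipotent, and mixed Hodge theory shows that they are not all trivial. {\bf Section \ref{S:cubic}} treats some exceptional leaves of cubic differentials and concludes.

\subsection{Notes and references}
Yu and Zhong \cite{YZ} have identified the commensurability classes of the lattices listed in \cite{GP1}. They record the general discreteness problem as open.

In genus zero, Venkataramana \cite{Ve2} proved arithmeticity when the number of points is large compared with $k$ and their orders are prime to $k$. The strategy of Section \ref{S:alg} is his, and Lemma \ref{hyperplane} is a variant of the inductive step in \cite[\S2]{Ve2}. For the action of the {\it full} mapping class group on the homology of covers, arithmeticity or Zariski density is known in many cases; see Looijenga \cite{Lo1,Lo2} and Landesman, Litt and Sawin \cite{LLS}. A leaf has codimension $g$ in $\mathscr M_{g,n}$ and its monodromy preserves a framing, so these results do not apply to it. For abelian differentials ($k=1$) the monodromy is known by \cite{AMY,GR,CS}, and for quadratic differentials Zariski density is proved in \cite{BDG}.

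The surgeries we use come from \cite{Th,GP1,CG}. For $g\geq2$ we rely on the classification of the components of strata in the preprint \cite{AA} of Apisa and Aygun, stated as Theorem \ref{AA} below. The genus one case does not depend on it.

\section{\bf TWISTED HOMOLOGY AND MONODROMY}\label{S:hom}

\subsection{The space $V$}
Let $(X,\xi)$ be a $k$-differential in $\F$ and $\Sigma$ the underlying surface. Let $L$ be the local system of $K$-lines with monodromy $\rho$, defined away from the non-integral points. Its monodromy around $p_i$ is $\alpha_i=\zeta^{m_i}$. For $Y\subset\Sigma$, we write $H_1(Y)$ for the homology with coefficients in $L$ of $Y$ minus the non-integral points.

We set $V=H_1(\Sigma)$, with its non-degenerate intersection form $\la\cdot,\cdot\ra$. The lattice $V_{\mathcal O}$ is the image of the homology with coefficients in $\mathcal O$. Let $\widehat X\to X$ be the cyclic cover on which $\xi$ becomes a power $\omega^k$. Then $V$ is the summand of $H_1(\widehat X;\Q)$ on which the deck group acts through primitive $k$-th roots of unity. The period class is $[\omega]\in\mathrm{Hom}_K(V,\C)$.

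Let $\Mod(\F)$ be the image of the orbifold fundamental group of $\F$ in the pure mapping class group. Its elements preserve $\rho$, so they lift to $L$, uniquely up to $\mu_k$. The group $\Gamma=\Gamma(\F)$ consists of the automorphisms of $V$ induced by all these lifts. We say that $\F$, or $\Gamma$, is {\bf arithmetic} if $\Gamma$ has finite index in $\UO$. Determinants of elements of $\UO$ are roots of unity, so it makes no difference to use the special unitary group.

\subsection{Curves and arcs}
We use the following standard consequences of the Mayer--Vietoris sequence and the Picard--Lefschetz formula (compare \cite{DM,Lo1,Ve2}). The Dehn twist about a simple closed curve $a$ is denoted by $T_a$.

\smallskip\noindent{\bf (T1)} If $\rho(a)\neq1$, an annulus around $a$ has no homology, and $T_a^k$ acts trivially. If $Y$ is bounded by such curves, then $V=H_1(Y)\oplus H_1(\Sigma\setminus Y)$ orthogonally. If $a=\partial Y$, then $T_a$ acts by $\rho(a)^{\pm1}$ on the first summand and trivially on the second.

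\smallskip\noindent{\bf (T2)} If $\rho(a)=1$, then $a$ defines an isotropic class, up to $\mu_k$, and $T_a(x)=x+\la x,a\ra a$. Disjoint curves of this kind are orthogonal. They are linearly independent if $\rho$ is non-trivial on each complementary region. If $a$ cuts $\Sigma$ into two such regions, their homology groups inject into $V$, meet along $Ka$ and span $a^\perp$.

\smallskip\noindent{\bf (T3)} An arc joining non-integral points $p_i\neq p_j$ defines a class $e$, which is isotropic if and only if $\alpha_i\alpha_j=1$. The twist about the boundary of a neighbourhood of the arc acts by $R_e(x)=x+\epsilon\la x,e\ra e$ with $\epsilon\neq0$, and has determinant $(\alpha_i\alpha_j)^{\pm1}$. If a disc $D$ contains $s$ non-integral points, a chain of arcs $e_1,\dots,e_{s-1}$ through them is a basis of $H_1(D)$. One has $\la e_i,e_{i+1}\ra\neq0$, and $\la e_i,e_j\ra=0$ for $|i-j|\geq2$. Hence the $R_{e_i}$ act absolutely irreducibly on the quotient of $H_1(D)$ by its radical, if this quotient is non-zero.
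\smallskip

Every handle of $\Sigma$ contains a non-separating curve with trivial holonomy, because $\mu_k$ is cyclic. By (T2), when $d\geq3$ the space $V$ contains an isotropic line if $g\geq 1$, and a totally isotropic plane if $g\geq2$.

\subsection{Hodge theory}
Over a finite cover of $\F$, the space $V$ is the fibre of a polarised variation of Hodge structure. We use two facts.

\smallskip\noindent{\bf (H1)} Periods are local coordinates on strata \cite{Vee,BCGGM}. That is, the classes $[\omega]$ fill an open subset of their eigenspace in the cohomology of $\widehat X$ relative to the preimages of the cone points. In particular they fill an open subset of $\mathrm{Hom}_K(V,\C)$.

\smallskip\noindent{\bf (H2)} Subgroups of finite index in $\Gamma$ act semisimply on $V$, and their fixed vectors form a sub-Hodge structure \cite[\S4]{De}.
\smallskip

A leaf is {\bf minimal} if it has a single cone point $p_0$. This point is then integral.

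\begin{lemma}\label{nonsplit}
Let $\F$ be minimal, let $H=H_1(\Sigma\setminus\{p_0\})$, and let $c\in H$ be the class of a small loop around $p_0$. Then the line $Kc$ has no complement in $H$ that is invariant under the monodromy.
\end{lemma}

\begin{proof}
By Poincar\'e duality, $H$ is the primitive summand of $H^1(\widehat X,\widehat P;\Q)$, where $\widehat P$ is the preimage of $p_0$. The line $Kc$ corresponds to its part $W_0$ of weight zero. Over a finite cover of $\F$, this is an admissible variation of mixed Hodge structure in which $W_0$ is constant. An invariant complement would give a flat projection $H\to W_0$.

By the theorem of the fixed part \cite{SZ,An}, the flat sections of $\mathrm{Hom}_\Q(H,W_0)$ form a mixed Hodge structure. Restriction to $W_0$ is a morphism from it to $\mathrm{End}_\Q(W_0)$, and the latter has type $(0,0)$. By strictness, there would be a flat projection $\pi:H_\C\to W_{0,\C}$ that respects the Hodge filtration. Since $[\omega]\in F^1$ and $F^1W_{0,\C}=0$, we would have $\pi[\omega]=0$ for every surface. But $\pi$ is not zero on the eigenspace of $[\omega]$, since this eigenspace meets $W_{0,\C}$ non-trivially. This contradicts (H1).
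\end{proof}

\section{\bf CRITERIA FOR ARITHMETICITY}\label{S:alg}

In this section $d\geq3$, the space $V$ contains an isotropic vector, and $\Gamma\subset\UO$ acts semisimply on $V$. The {\bf real rank} of $V$ is the sum of the real ranks of $\mathrm{SU}(V)$ at the places of $K_+$. It is at least $2$ if $K_+\neq\Q$ or if $V$ contains a totally isotropic plane.

\begin{thm}[\cite{Va,Ra,Ve1}; see {\cite[\S2]{Ve2}}]\label{RV}
Let $G$ be an absolutely almost simple group over a number field, whose ranks at the archimedean places add up to at least $2$. Let $N^+$ and $N^-$ be the unipotent radicals of two opposite proper parabolic subgroups defined over that field. A group of integral points of $G$ that contains subgroups of finite index in the integral points of $N^+$ and $N^-$ is arithmetic.
\end{thm}

Let $c\neq0$ be isotropic, and let $\Gamma_c$ be the stabiliser of $Kc$ in $\Gamma$. Let $N_c$ be the group of isometries acting trivially on $Kc$ and on $c^\perp/Kc$. Sending $u$ to $(u-1)|_{c^\perp}$ maps $N_c$ onto
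$$E_c=\mathrm{Hom}_K(c^\perp/Kc,Kc)=\{\la\cdot,w\ra c:\ w\in c^\perp\}.$$
The kernel is the group $Z_c$ of transvections $x\mapsto x+t\la x,c\ra c$ with $t\in K_+$. Let $M_c\subset E_c$ be the $\Q$-span of the image of $\Gamma\cap N_c$. It is invariant under $\Gamma_c$. We call $c$ {\bf saturated} if $M_c=E_c$. This property passes to subgroups of finite index.

\begin{lemma}\label{crit}
\begin{enumerate}
\item If the real rank is at least $2$ and some $c$ is saturated, then $\Gamma$ is arithmetic.
\item If the parameters $t$ of the elements of $\Gamma\cap Z_c$ span $K_+$ over $\Q$, then $M_c$ is a $K_+$-vector space.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\Gamma\cap Z_c\neq1$. Then $\la c,\gamma c\ra\neq0$ for some $\gamma\in\Gamma$. Otherwise the conjugates of $\Gamma\cap Z_c$ would generate a non-trivial unipotent normal subgroup, contrary to semisimplicity.

(1) The commutator of two elements of $N_c$ with images $\la\cdot,w\ra c$ and $\la\cdot,w'\ra c$ is the transvection with parameter $\pm2\,\mathrm{Re}\la w,w'\ra$. So $\Gamma\cap N_c$ has finite index in the integral points of $N_c$. The same holds for the opposite group $N_{\gamma c}$, and Theorem \ref{RV} applies.

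(2) We may assume $K_+\neq\Q$. Apply Theorem \ref{RV} to $\mathrm{SU}(Kc+K\gamma c)\simeq\mathrm{SL}_2(K_+)$. For every $u$ in a subgroup of finite index of the units of $K_+$, the group $\Gamma$ contains the map $c\mapsto uc$, $\gamma c\mapsto u^{-1}\gamma c$ that is the identity on the orthogonal complement. This map acts on $E_c$ by the scalar $u$. These units generate $K_+$, since a proper subfield has a unit group of smaller rank.
\end{proof}

\begin{lemma}\label{scalar}
Suppose that $c^\perp=Kc\oplus V_R$, and that $R\in\Gamma_c$ acts on the two summands by scalars whose ratio is $\lambda\neq1$. Then $M_c$ is a $\Q(\lambda)$-vector space. If some $\gamma\in\Gamma_c$ does not preserve $V_R$, then $[R,\gamma]$ belongs to $N_c$ and has non-zero image in $E_c$. If in addition $\Gamma_c$ acts $K$-irreducibly on $E_c$ and $M_c$ is a $K$-vector space, then $c$ is saturated.
\end{lemma}

\begin{proof}
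The element $R$ acts on $E_c$ by the scalar $\lambda$. The commutator acts trivially on $Kc$ and on $c^\perp/Kc$. It is trivial on $c^\perp$ only if $\gamma$ preserves the eigenspaces of $R$ there. The last assertion follows.
\end{proof}

Let $V'\subset V$ be a non-degenerate subspace. We say that $\Gamma$ is {\bf full on} $V'$ if it contains a subgroup of finite index of the pointwise stabiliser of $V'^\perp$ in $\UO$. In that case, for isotropic $c\in V'$, the space $M_c$ contains $\la\cdot,w\ra c$ for every $w\in c^\perp\cap V'$.

\begin{lemma}\label{hyperplane}
Assume that $V$ contains a totally isotropic plane. If $\Gamma$ is full on a non-degenerate hyperplane $V'$ and does not preserve it, then $\Gamma$ is arithmetic.
\end{lemma}

\begin{proof}
Write $V'=e^\perp$. This space contains an isotropic vector, so it is spanned by isotropic vectors. Choose $\gamma\in\Gamma$ with $\gamma V'\neq V'$, and an isotropic vector $a\in\gamma V'\setminus V'$. Then $\Gamma$ contains a non-trivial transvection $T$ along $a$, and $Ke+Ka$ is a hyperbolic plane. By Witt's theorem its orthogonal complement contains an isotropic vector $c\neq0$.

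The vector $c$ lies in both $V'$ and $TV'$, and $\Gamma$ is full on both. They cut distinct hyperplanes on $c^\perp$, because $Te\notin Ke+Kc$. Hence $c$ is saturated.
\end{proof}

In real rank one, the Hodge structures on $V$ are parametrised by a complex ball $\mathbb B$, and we have the following classical substitute.

\begin{lemma}\label{borel}
If the real rank is one and the period map of $\F$ to $\mathbb B$ is a submersion at some point, then $\F$ is arithmetic.
\end{lemma}

\begin{proof}
Let $\Lambda\subset\UO$ be torsion-free of finite index. The period map from a finite cover of $\F$ to $\Lambda\backslash\mathbb B$ is algebraic \cite{Bo}. It is dominant, so its image on fundamental groups has finite index.
\end{proof}

\section{\bf SURGERIES AND HYPERELLIPTIC LEAVES}\label{S:surg}

Suppose that $k$ is odd and all orders are even. Let $w$ be $k$ times the winding number for the flat metric. The {\bf Arf invariant} of the leaf is
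$$\sum_i\big(w(a_i)+1\big)\big(w(b_i)+1\big)\bmod 2,$$
where $(a_i,b_i)$ is a symplectic basis of simple closed curves \cite[\S2]{AA}. A leaf is {\bf hyperelliptic} if the divisor of each of its differentials is invariant under an involution with quotient the sphere.

\subsection{Splitting a cone point}
Let $\F'$ be a leaf with a cone point $p_0$ of order $m=m_1+\dots+m_s$. It is a component of the zero locus of a section of the universal Jacobian. This section is transverse to zero because $\rho\neq1$, by Veech's submersion theorem \cite{Vee}. Replacing $mp_0$ by $\sum m_ip_i$, with the $p_i$ close to $p_0$, perturbs the section slightly. By the implicit function theorem, every small configuration $(p_1,\dots,p_s)$ is realised after a small change of the surface, continuously over compact families.

The surfaces of the new stratum that are close to $\F'$ thus lie in a single leaf $\F$, the {\bf splitting} of $\F'$ (see \cite[\S3]{CG}, \cite{CMZ}). Let $D$ be a small disc containing $p_1,\dots,p_s$. Lifting loops gives the following.

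\smallskip\noindent{\bf (S)} The group $\Mod(\F)$ contains the pure braid group of $D$. Each element of $\Mod(\F')$ is induced by an element of $\Mod(\F)$ that is the identity on $D$.
\smallskip

If $p_0$ is non-integral, then $V=V(\F')\oplus H_1(D)$ by (T1). If moreover $\F'$ is arithmetic, then $\Gamma(\F)$ is full on $V(\F')$, because the elements given by (S) act on $H_1(D)$ by roots of unity.

Splitting into even orders preserves the Arf invariant. In genus at least two, the splitting of a non-hyperelliptic leaf is non-hyperelliptic, as one sees by passing to the limit. A minimal leaf is never hyperelliptic: $p_0$ would be a Weierstrass point, and $\xi$ would be a $k$-th power.

\subsection{The Devil's surgery}
We need the surgery of \cite[\S6.3]{GP1} for arbitrary angles. Let $\F'$ be a leaf of genus $g-1$ with two non-integral points $q_1,q_2$ of orders $\kappa_1-k$ and $\kappa_2-k$. In a suitable coordinate at $q_j$, one has $\xi=z_j^{\kappa_j}(dz_j/z_j)^k$. Take the $k$-differential on the sphere with orders $\kappa_1+\kappa_2$, $-\kappa_1-k$ and $-\kappa_2-k$. Its poles have non-trivial holonomy, so it has the normal forms $y_j^{-\kappa_j}(dy_j/y_j)^k$ there.

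Glue the two surfaces by $y_jz_j=t_j$, where $t_1^{\kappa_1}=t_2^{\kappa_2}$ is small. After the differential on the sphere is rescaled by $(-1)^kt_1^{\kappa_1}$, the two differentials agree. The result belongs to a leaf $\F$ of genus $g$, in which $q_1$ and $q_2$ are replaced by one point of order $\kappa_1+\kappa_2$. Conversely, every surface of the stratum that is close to such a nodal curve arises in this way \cite{BCGGM,CMZ}.

Let $\delta_1,\delta_2$ be the two gluing curves, and let $Y$ be the annulus that they bound, which contains the new point. By (T1), $V=V(\F')\oplus H_1(Y)$. The last summand is zero if the new point is integral, and is a line otherwise. The construction has three properties.

\smallskip\noindent{\bf (D1)} A subgroup of finite index of $\Mod(\F')$ extends to $\Mod(\F)$, preserving $Y$. Indeed, there are finitely many choices of the coordinates $z_j$, and every loop that preserves them lifts. So if $\F'$ is arithmetic, $\Gamma(\F)$ is full on $V(\F')$.

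\smallskip\noindent{\bf (D2)} Let $\ell=\mathrm{lcm}(\kappa_1,\kappa_2)$. Rotating $t_1$ and $t_2$ shows that $R=T_{\delta_1}^{\ell/\kappa_1}T_{\delta_2}^{\ell/\kappa_2}$ belongs to $\Mod(\F)$. The lift of $R$ that is trivial outside $Y$ and its collars acts on $L|_Y$ by $\zeta^{\pm\ell}$.

\smallskip\noindent{\bf (D3)} If the Arf invariant of $\F'$ is defined, then $\F$ has the same one. Indeed, the new handle contains $\delta_1$, and $w(\delta_1)=\pm\kappa_1$ is odd.

\subsection{Hyperelliptic leaves}

\begin{prop}\label{hyp}
A hyperelliptic leaf with $g\geq1$ has signature of the form $(x,y)$, $(x,l,l)$ or $(l,l,l',l')$. If $d\geq3$ and the real rank is at least $2$, it is arithmetic.
\end{prop}

\begin{proof}
Suppose that the involution fixes $u$ cone points and exchanges $v$ pairs, so that $n=u+2v$. The quotient is a flat sphere with $2g+2-u$ points of angle $\pi$ and $u+v$ other marked points. Comparing dimensions gives $2g-3+n\leq 2g-1+v$, that is, $u+v\leq2$. The product of the local holonomies on the sphere is $1$, and $\rho$ has order at least $3$. Hence $u+v=2$, and the two other points $x_1,x_2$ have holonomies $\alpha$ and $\pm\alpha^{-1}$ with $\alpha\neq\pm1$. One of $\pm\alpha$ is a value of $\rho$, so $\Q(\alpha)=K$.

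No cone point is integral, so $d=2g+2-u$. This is the dimension of the twisted homology of the sphere, which is therefore identified with $V$. The leaf dominates the moduli space of pointed spheres. It thus suffices to find a saturated vector for the pure braid group of the sphere.

Let $s_1,\dots,s_d$ be the points of angle $\pi$. Take a chain of arcs $e_1,e_2,\dots$ through $s_1,s_2,x_1,s_3,\dots,s_d,x_2$, in this order. The class $c=e_1$ is isotropic. Let $R$ be the twist about the boundary of a neighbourhood of $e_1\cup e_2$, and let $V_R$ be the homology of the complementary disc. Then $c^\perp=Kc\oplus V_R$, and the ratio of the eigenvalues of $R$ is $\alpha^{\pm1}$. The braids of the complementary disc fix $c$ and act irreducibly on $V_R$.

Finally, $R_{e_3}$ fixes $c$ and does not preserve $V_R$. Indeed $e_4\in V_R$ and $\la e_4,e_3\ra\neq0$, while $e_3\notin V_R$ because $\la e_2,e_3\ra\neq0$. Lemmas \ref{scalar} and \ref{crit} conclude the proof.
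\end{proof}

\section{\bf FLAT TORI}\label{S:one}

In this section $g=1$ and $r\geq3$. Let $\Mod_\rho$ be the stabiliser of $\rho$ in the pure mapping class group of the torus marked at the non-integral points, and let $\Gamma_\rho\subset\UO$ be the corresponding group. It acts semisimply, for the same reason as in (H2).

If there is an integral point, then $\F$ dominates $\mathscr M_{1,r}$: one can solve $\sum m_ip_i\sim0$ for that point. So $\Gamma(\F)$ has finite index in $\Gamma_\rho$, and Proposition \ref{whole} below settles this case. From now on we assume $n=r$.

\subsection{Coordinates}
We use the description of \cite[\S1.2]{GP2}. Set
$$A=\big\{(\tau,z)\in\mathbb H\times\C^n/\C:\ z_i-z_j\notin\Z+\Z\tau\ \text{ for } i\neq j\big\}.$$
The space $\mathscr M_{1,n}$ is the quotient of $A$ by $\mathrm{SL}_2(\Z)$ and the lattice translations of the $z_i$. The leaves are the images of the connected hypersurfaces $P_\lambda\cap A$, where
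$$P_\lambda=\Big\{\sum m_iz_i=\lambda_1+\lambda_2\tau\Big\},\qquad\lambda\in\Z^2.$$
They are all non-empty when $n\geq3$. Put $h=\gcd(m_1,\dots,m_n)$. Modulo $h$, the values of $w$ on a horizontal and on a vertical curve are $\pm\lambda_2$ and $\pm\lambda_1$. Hence the holonomy has image $\mu_k$ if and only if $\gcd(h,\lambda_1,\lambda_2,k)=1$. When the Arf invariant is defined, it equals $(\lambda_1+1)(\lambda_2+1)$. These formulas also hold for $n=2$.

\subsection{The stabiliser of $\rho$}
By \cite[Lemma 10.1]{GP1}, we can write $\Sigma=W\cup D$, where $D$ is a disc containing the cone points and $W$ is a one-holed torus with a basis $a,b$ such that $\rho(a)=1$ and $\rho(b)=\zeta$.

\begin{prop}\label{whole}
The group $\Gamma_\rho$ is arithmetic.
\end{prop}

\begin{proof}
Suppose first that the real rank is one, so that $k\in\{3,4,6\}$. Replacing $\rho$ by its conjugate if needed, we have $\sum\{-m_i/k\}=1$. We can then change the $m_i$ modulo $k$ so that $0<m_1<k$, all the others lie in $(-k,0)$, and the sum is zero. With a suitable $\lambda$, the character $\rho$ is the holonomy of a leaf with this signature. That leaf is arithmetic by the Corollary in the introduction of \cite{GP1}, and its group is contained in $\Gamma_\rho$.

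In higher rank we show that $c=[\partial D]$ is saturated. By (T2), $c\neq0$ and $c^\perp=H_1(D)$.

\smallskip\noindent{\it Step 1: $M_c$ is a $K_+$-vector space.}
Let $j$ be prime to $k$. Since $\mathrm{SL}_2(\Z)$ surjects onto $\mathrm{SL}_2(\Z/k)$, the torus $W$ has a basis $a_j,b_j$ with $\rho(a_j)=1$ and $\rho(b_j)=\zeta^j$. Its boundary is the commutator of these loops, so
\begin{equation}\label{fox}
c=\pm(1-\zeta^j)[a_j]
\end{equation}
when all classes are normalised at a base point on $\partial D$. Hence $T_{a_j}\in\Gamma_\rho$ is the transvection along $c$ with parameter
$$t_j=|1-\zeta^j|^{-2}=\frac1{4\sin^2(\pi j/k)}.$$
The $t_j$ are the Galois conjugates of $t_1\in K_+$. Recall that $\pi^2/\sin^2\pi x=\sum_{\nu\in\Z}(x+\nu)^{-2}$. For every even Dirichlet character $\chi$ modulo $k$, this gives
$$\sum_{j}\chi(j)\,t_j=\frac{k^2}{2\pi^2}\,L(2,\chi)\neq0.$$
So the $t_j$ span $K_+$ over $\Q$, a fact due to Okada \cite{Ok}. Lemma \ref{crit}(2) applies.

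\smallskip\noindent{\it Step 2: braids.}
The pure braid group of $D$ fixes $c$ and acts absolutely irreducibly on $E_c$, by (T3). Let $e_1,\dots,e_{n-1}$ be a chain of arcs, and let $R$ be the twist about the boundary of a neighbourhood of $e_1\cup\dots\cup e_{n-2}$. It satisfies the assumptions of Lemma \ref{scalar}, with $V_R$ spanned by $e_1,\dots,e_{n-2}$ and with ratio $\alpha_n^{\pm1}$. Since $R_{e_{n-1}}$ does not preserve $V_R$, we get $M_c\neq0$.

By symmetry, $M_c$ is stable under multiplication by each $\alpha_i$. If some $\alpha_i$ is not real, then $K_+(\alpha_i)=K$, and $c$ is saturated.

\smallskip\noindent{\it Step 3: the case where all $\alpha_i=-1$.}
Here $n\geq4$. The local system on $D$ is defined over $\Q$, which gives a rational form $E_\Q$ of $E_c$ that is invariant under braids. The commutator found in Step 2 has its image in $E_\Q$. Thus $M_c$ contains $K_+E_\Q$. The quotient $E_c/K_+E_\Q$ is irreducible over $K_+$, so it is enough to find one element of $M_c$ outside $K_+E_\Q$.

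Let $y\subset D$ be a based loop around $p_1$ and $p_2$. Orient it so that the product $ay$ is homotopic to a simple curve $a'$. The three curves $a$, $y$, $a'$ have trivial holonomy, and $[a']=[a]+[y]$. The element $T_{a'}T_a^{-1}T_y^{-1}$ acts on $c^\perp$ by $x\mapsto x+\la x,y\ra a$. By \eqref{fox}, its image in $E_c$ is $\pm(1-\zeta)^{-1}\la\cdot,y\ra c$. Now $\la\cdot,y\ra c$ is a non-zero element of $E_\Q$, and $(1-\zeta)^{-1}$ is not real. This finishes the proof.
\end{proof}

\subsection{General leaves}
For fixed $\tau$, the fibre $A_\tau$ is the complement of a periodic arrangement of hyperplanes. Call $\F$ {\bf special} if $P_\lambda$ contains a codimension two intersection of these hyperplanes. In that case $\sum m_iz_i$ is a combination of two forms $z_i-z_j$, and $\lambda\in h\Z^2$. So for a special leaf we may take $\lambda=0$, we have $\gcd(h,k)=1$, and either $n=3$ or the signature is $(l,-l,l',-l')$.

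\begin{prop}\label{general}
If $\F$ is not special, then $\Gamma(\F)$ has finite index in $\Gamma_\rho$.
\end{prop}

\begin{proof}
We first show that $\pi_1(P_\lambda\cap A)\to\pi_1(A)$ is onto, by the usual argument of Zariski (see \cite[Lemma 1.5]{No}). In the real coordinates $z=x+y\tau$, both spaces are products with $\mathbb H$, so we may fix $\tau$.

Since $n\geq3$, there is $v\in\Z^n$ with distinct entries and $\sum m_iv_i=0$. Project $\C^n/\C$ along $v$ onto $B\simeq\C^{n-2}$. The fibres are lines transverse to all the hyperplanes of the arrangement. As $v$ is rational, the codimension two intersections project to a locally finite union $\Delta$ of hyperplanes of $B$. The map $A_\tau\to B$ is a surjective submersion, and it is a fibration over $B\setminus\Delta$. The group $\pi_1(B\setminus\Delta)$ is generated by meridians, and each of them lifts to a loop that is contractible in $A_\tau$. Hence $\pi_1(A_\tau)$ is generated by loops in any fibre over $B\setminus\Delta$. Since $\F$ is not special, $P_\lambda$ contains such a fibre. This proves the claim.

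It follows that $\Mod(\F)$ is the whole stabiliser of $\lambda$, for the action of the mapping class group on the set $\Z^2$ of hypersurfaces $P_\lambda$. Let $N$ be the normal subgroup of $\Mod_\rho$ consisting of the elements that act on $V$ by scalars. It remains to see that $N$ has finitely many orbits in $\Z^2$.

Let $\beta\subset W$ be a simple curve in the class $b$ or $a+b$, so that $\rho(\beta)=\zeta$. Sliding it across $p_1$, on one side or the other, gives a curve $\beta'$ with holonomy $\zeta\alpha_1$ or $\zeta\alpha_1^{-1}$. Since $k\geq3$, we can choose the side so that $\rho(\beta')\neq1$. Then $T_\beta^kT_{\beta'}^{-k}\in N$ by (T1). This mapping class pushes $p_1$ around $\beta$ exactly $k$ times. It therefore translates $\lambda$ by $\pm km_1[\beta]$, where $[\beta]\in\Z^2$ is the homology class in the closed torus. The two choices of $\beta$ give independent translations.
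\end{proof}

\subsection{Special leaves}

\begin{prop}\label{special}
Special leaves are arithmetic.
\end{prop}

\begin{proof}
{\it Three points.} Number the points so that $m_1$ and $m_2$ have the same sign and $|m_1|\leq|m_2|$. The integers $l_i=|m_i|/h$ are pairwise coprime, and $l_3=l_1+l_2$. We parametrise $P_0$ by $\tau$ and $s\in\C$, with $z=(l_2s,-l_1s,0)$.

Take the base point at a small $s>0$, let $D$ be a small disc containing the three points, and let $W$ now be its complement. Then $\rho$ is trivial on $W$. So $V=H_1(W)\oplus Ke_0$ orthogonally, where $Ke_0$ is the image of $H_1(D)$. Let $c$ be the class of a horizontal curve at height $\mathrm{Im}(\tau)/2$. Then $c^\perp=Kc\oplus Ke_0$. The group $\Gamma_c$ contains two useful elements.

The first is obtained by following $z\mapsto-z$ by a half turn of $s$ around $0$. This element $R$ acts by $-1$ on $H_1(W)$ and trivially on $e_0$.

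For the second, increase $s$ along the real axis. The first collision occurs at $s=1/l_3$ and involves only $p_1$ and $p_2$. The loop around it gives $R_e$, where $e$ is the horizontal arc that joins these points the long way round the torus. The class $e$ lies in $c^\perp$ and is not isotropic. It is not in $Ke_0$, because the arc crosses a vertical curve of $W$ once. Hence $R_e$ does not preserve $Ke_0$.

Suppose that $K_+\neq\Q$. If $l_1=l_2$, the leaf is hyperelliptic and Proposition \ref{hyp} applies. Otherwise $l_2\geq2$, and at $s=1/l_2$ only $p_1$ and $p_3$ collide. Going there close to the real axis, we get a second complex reflection that fixes $c$. The two reflections act on the line $E_c$ by $\alpha_3^{\pm1}$ and $\alpha_2^{\pm1}$. These generate $\mu_k$, since $\gcd(m_2,m_3)=h$ is prime to $k$. By Lemma \ref{scalar}, applied to $R$ and $\gamma=R_e$, the vector $c$ is saturated.

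Suppose now that $K_+=\Q$, so that the real rank is one and $\mathbb B$ has dimension two. As $s\to0$, the curve $\widehat X$ degenerates to a curve of compact type, made of a cover of a sphere and $k$ copies of the torus. So the period map $\Phi(\tau,s)$ extends holomorphically to $s=0$. There, $H_1(W)\oplus Ke_0$ is a decomposition of Hodge structures, and $\Phi(\cdot,0)$ is an isomorphism onto the complex geodesic $\mathbb B'\subset\mathbb B$ defined by $e_0$.

If $\Phi$ had rank at most one everywhere, the constant rank theorem and analytic continuation would show that its whole image lies in $\mathbb B'$. Then $\Gamma$ would preserve $\mathbb B'$, hence $Ke_0$, which is false. Lemma \ref{borel} applies.

\smallskip\noindent{\it Four points.} The signature is $(l,-l,l',-l')$ with $0<l,l'<k$. The space $V$ contains a totally isotropic plane, spanned by a horizontal curve and a curve around $p_1,p_2$. If $l=l'$, the leaf is hyperelliptic.

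Otherwise, intersect $P_0$ with $z_1=z_4$ and with $z_2=z_3$. This exhibits $\F$ as the splitting of two leaves, with signatures $(l-l',-l,l')$ and $(l'-l,l,-l')$. Both are arithmetic by the three point case. So $\Gamma$ is full on two hyperplanes $V'$ and $V''$. By \eqref{sig}, the area form has signature $(1,2)$ on one of them and $(2,1)$ on the other, so $V'\neq V''$. A group that is full on $V''$ preserves no other hyperplane. Lemma \ref{hyperplane} concludes the proof.
\end{proof}

Propositions \ref{whole}, \ref{general} and \ref{special} prove the Theorem for $g=1$.

\section{\bf INDUCTION ON THE GENUS}\label{S:high}

Let $g\geq2$, and assume that the Theorem holds in genus $g-1$. Put $m=k(2g-2)$. Call a minimal leaf of genus $g$ {\bf good} if it is obtained by a Devil's surgery in which $\kappa_1$ is prime to $k$. Then $\kappa_2=m-\kappa_1$ is prime to $k$ as well.

\subsection{Splittings of good leaves}

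\begin{prop}\label{main}
Let $\F$ be a good minimal leaf or a splitting of one. If $d\geq3$, then $\F$ is arithmetic.
\end{prop}

\begin{proof}
Let $\F_1$ be the good leaf, and let $\F'$ be the leaf with two cone points from which it is obtained. Put $V'=V(\F')=V(\F_1)$.

\smallskip\noindent{\it Step 1: the minimal leaf.}
If $g\geq3$, then $\F'$ is arithmetic by induction, and so is $\F_1$ by (D1). By (S), this proves the proposition when all points of $\F$ are integral.

We claim that $\Gamma(\F_1)$ acts irreducibly on $V'$ for every $g\geq2$. Only $g=2$ remains. Then $\F'$ is a leaf of tori, and we may take $\lambda_2=0$. The loop $\tau\mapsto\tau+1$ gives the twist about a horizontal curve with trivial holonomy, which is a non-trivial transvection. Every subgroup of finite index in $\Gamma(\F')$ contains a power of it and is semisimple. Since $\dim V'=2$, such a subgroup is irreducible, and (D1) gives the claim.

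\smallskip\noindent{\it Step 2: two non-integral points.}
Suppose that $n=r=2$. Let $D$ be the disc of the splitting and $c=[\partial D]$. By (T2), $c^\perp$ is the space $H$ of Lemma \ref{nonsplit} for $\F_1$. By (S), every automorphism of $H$ that comes from the monodromy of $\F_1$ is the restriction of an element of $\Gamma_c$.

By (T1), $H=V'\oplus Kc$, where $Kc$ is the homology of $Y$ minus the cone point. The element $R$ of (D2) is the identity on $V'$ and multiplies $c$ by $\zeta^{\pm\ell}$. This is a primitive $k$-th root of unity, so $M_c$ is a $K$-vector space. By Lemma \ref{nonsplit}, some element of $\Gamma_c$ does not preserve $V'$. By Step 1, $\Gamma_c$ acts irreducibly on $E_c$. Hence $c$ is saturated by Lemma \ref{scalar}, and $\F$ is arithmetic by Lemma \ref{crit}.

\smallskip\noindent{\it Step 3: the general case.}
Suppose that $r\geq2$ and $n\geq 3$. Let $p_1$ be a non-integral point of smallest order. Then $m-m_1>0$: this is clear if $m_1<0$, and otherwise all orders are positive. Let $\F_2$ be the splitting of $\F_1$ with signature $(m_1,m-m_1)$. Then $\F$ is a splitting of $\F_2$. We have discs $D_2\subset D$, where $D$ contains all the cone points and $D_2$ contains all of them except $p_1$. Write $V=V_2\oplus H_1(D_2)$ with $V_2=V(\F_2)$. By Step 2, $\Gamma$ is full on $V_2$.

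Let $a\subset\Sigma\setminus D$ be a non-separating curve with trivial holonomy, chosen so that $\rho$ is non-trivial on $\Sigma\setminus(D\cup a)$. The classes $a$ and $c=[\partial D]$ lie in $V_2$ and are independent by (T2). Consider
$$U=\big\{x\in a^\perp:\ \la\cdot,tx\ra a\in M_a\ \text{ for all }t\in K\big\}.$$
This $K$-subspace contains $a^\perp\cap V_2$. It is invariant under the pure braid group of $D$, which fixes $a$ and lies in $\Mod(\F)$ by (S).

Take a chain $e_1,\dots,e_{r-1}$ in $D$ that starts at $p_1$, with $e_2,\dots,e_{r-1}$ in $D_2$. Choose $x\in a^\perp\cap V_2$ with $\la x,c\ra\neq0$. The class $c$ is a combination of the $e_i$, and $x$ is orthogonal to $e_i$ for $i\geq2$. Hence $\la x,e_1\ra\neq0$. Applying $R_{e_1}$ to $x$ gives $e_1\in U$. Applying $R_{e_2},R_{e_3},\dots$ in turn gives $e_i\in U$ for all $i$. So $U$ contains $(a^\perp\cap V_2)\oplus H_1(D_2)=a^\perp$, and $a$ is saturated.
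\end{proof}

\subsection{Listing the leaves}
We do not distinguish leaves that differ by a renumbering of the cone points.

\begin{thm}[{\cite[Theorem 1.1]{AA}}]\label{AA}
Let $g\geq2$ and $k\geq3$. Each signature carries exactly one non-hyperelliptic leaf, unless $k$ is odd and all orders are even. In that case it carries two, with different Arf invariants. The only exceptions occur for $k=3$:
\begin{itemize}
\item in genus $2$, the signatures $(6)$, $(4,2)$ and $(2,2,2)$ carry one such leaf;
\item in genus $3$, the signatures $(12)$, $(8,4)$ and $(4,4,4)$ carry three.
\end{itemize}
\end{thm}

\begin{prop}\label{list}
Every non-hyperelliptic leaf of genus $g\geq2$ is a good minimal leaf or a splitting of one, except possibly in the following cases:
\begin{enumerate}
\item[(a)] $k=3$, $g=2$, all orders are even and one of them is $-2$;
\item[(b)] $k=3$, $g=3$, and the signature is $(12)$, $(8,4)$ or $(4,4,4)$.
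\end{enumerate}
\end{prop}

\begin{proof}
Perform the Devil's surgery with $(\kappa_1,\kappa_2)=(1,m-1)$ on a leaf $\F'$ of genus $g-1$ and signature $(1-k,m-1-k)$. The result is a good minimal leaf.

For $g\geq3$, such a leaf $\F'$ exists by Theorem \ref{AA}, with either Arf invariant if $k$ is odd. For $g=2$ the signature is $(1-k,k-1)$, and we take $\lambda=(1,0)$. If $k\geq5$ is odd, we can also take $\lambda=(2,0)$, which has the other Arf invariant.

By (D3), there is always a good minimal leaf, and for odd $k$ there is one with each Arf invariant unless $(k,g)=(3,2)$. Their splittings are non-hyperelliptic, exist for every signature, and keep the Arf invariant when it is defined. For $(k,g)=(3,2)$, the even signatures that do not contain $-2$ are $(6)$, $(4,2)$ and $(2,2,2)$. The proposition now follows from Theorem \ref{AA}.
\end{proof}

\section{\bf CUBIC DIFFERENTIALS AND END OF THE PROOF}\label{S:cubic}

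In the next two subsections $k=3$.

\subsection{Genus two}

\begin{prop}\label{cubic2}
The non-hyperelliptic leaves $\F$ of case {\rm(a)} are arithmetic.
\end{prop}

\begin{proof}
By Theorem \ref{AA}, such a leaf is determined by its signature and its Arf invariant.

\smallskip\noindent{\it First case: some positive order, say $m_1$, is not congruent to $1$ modulo $3$.}
Let $\F'$ be a leaf of tori with signature $(-2,m_1-4,m_2,\dots,m_n)$ and with the same Arf invariant as $\F$. It exists, with $\lambda=(0,0)$ or $(1,0)$. It has at least three non-integral points, so it is arithmetic. Perform the Devil's surgery at its first two points, with $(\kappa_1,\kappa_2)=(1,m_1-1)$.

The result is not hyperelliptic. Indeed, by Proposition \ref{hyp} the only signature at issue is $(8,-2)$. For that signature, the limit of the involution on the nodal curve would have to exchange $q_1$ and $q_2$, whose orders $-2$ and $4$ are different. By (D3), the result is therefore $\F$.

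If $3$ divides $m_1$, then $V=V(\F')$ and we are done. Otherwise $m_1\equiv2\bmod3$. Then $V=V(\F')\oplus Ke$, and $\Gamma$ is full on $V(\F')$. Suppose that $\Gamma$ preserves this hyperplane. Then $Ke$ is the space of fixed vectors of a subgroup of finite index, so it is a sub-Hodge structure by (H2).

By \eqref{sig}, the positive index $p$ is the same for $\F$ and $\F'$, since $1+\frac13=\frac23+\frac23$. So the line of $\mathrm{Hom}_K(V,\C)$ dual to $e$ is negative, hence of type $(0,1)$. It follows that the period of $\omega$ on $e$ vanishes identically, contrary to (H1). Thus $\Gamma$ does not preserve the hyperplane, and Lemma \ref{hyperplane} applies.

\smallskip\noindent{\it Second case: all orders are congruent to $1$ modulo $3$.}
Then $n\geq3$. Number the points so that $m_1>0$ and $m_n=-2$. Let $\F'$ be the non-hyperelliptic leaf with signature $(m_1+m_2,m_3,\dots,m_n)$ and with the same Arf invariant as $\F$. It falls under the first case, and $\F$ is its splitting. So $\Gamma$ is full on the hyperplane $V(\F')$, whose orthogonal complement is $H_1(D)$.

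The preimage $\widehat D\subset\widehat X$ of $D$ is a triple cover, branched at two points, with connected boundary. It is thus a one-holed torus. So $H_1(\widehat D;\Z)$ is a unimodular sublattice of $H_1(\widehat X;\Z)$, and it spans $H_1(D)$ over $\Q$. If $\Gamma$ preserved $V(\F')$, this sublattice would be a sub-Hodge structure by (H2). The Jacobian of $\widehat X$ would then be a product of principally polarised abelian varieties. This is impossible, because its theta divisor is irreducible. Lemma \ref{hyperplane} applies again.
\end{proof}

\subsection{Genus three}

\begin{prop}\label{cubic3}
The leaves of case {\rm(b)} are good minimal leaves or splittings of such leaves.
\end{prop}

\begin{proof}
Write $\mathrm{div}(\xi)=4P$. We construct three good leaves with signature $(12)$. They will be told apart, as in \cite{AA}, by the Arf invariant and the generic value of $h^0(P)$.

\smallskip\noindent{\it Two leaves with $h^0(P)=1$.}
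Apply the Devil's surgery with $(\kappa_1,\kappa_2)=(1,11)$ to the two non-hyperelliptic leaves $\F'$ of signature $(-2,8)$. This gives two good leaves with different Arf invariants. Suppose that $h^0(3p_0)\geq2$ throughout one of them. By Riemann--Roch, each of its surfaces carries a holomorphic $1$-form that vanishes to order at least three at $p_0$.

Fix $X'\in\F'$ and let $t=t_2$ tend to $0$. If we forget $p_0$, we get a smoothing of $X'/(q_1\sim q_2)$ with local equation $uv=t^{12}$. Here $v$ is a coordinate at $q_2$, and $v(p_0)/t$ has a non-zero limit. After normalisation and extraction, the forms converge to a non-zero stable form. Write them as
$$\Big(c_0+\sum_{j\geq1}c_jv^j+\sum_{j\geq1}c_j'u^j\Big)\frac{dv}v .$$
In the coordinate $v'=v/t$, the bracket equals $c_0+c_1tv'+c_2t^2v'^2+O(t^3)$ near $p_0$. The triple zero forces $c_0$, $c_1t$ and $c_2t^2$ to be $O(t^3)$. So the limit is holomorphic on $X'$ and has a double zero at $q_2$, which is thus a Weierstrass point.

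The relation $8q_2-2q_1\sim3K_{X'}$ then gives $2q_1\sim K_{X'}$. As $X'$ was arbitrary, $\F'$ is hyperelliptic, which is a contradiction.

\smallskip\noindent{\it A leaf with $h^0(P)=2$.}
Consider the smooth plane quartics
$$f=y^3+(a_0+a_1x+a_2x^2)\,y+b_0+b_1x+b_2x^2+b_3x^3+x^4=0 .$$
They have a single point $\infty$ at infinity. The form $\eta=dx/f_y$ has divisor $4\infty$, and $x$ has a triple pole at $\infty$. So $\xi=x^4\eta^3$ has divisor $4P$, where $P$ is the fibre $x=0$, and $h^0(P)=2$. The function $x^4$ is not a cube, so $\xi$ is primitive.

The only remaining coordinate changes are the weighted scalings. Modulo these, the family has dimension $6$. Its subfamilies with signatures $(8,4)$ and $(12)$ are given by $4a_0^3+27b_0^2=0$ and by $a_0=b_0=0$, and they have dimensions $5$ and $4$. These three numbers are the dimensions of the corresponding leaves. We obtain a minimal leaf which, together with its splittings of signatures $(8,4)$ and $(4,4,4)$, has $h^0(P)=2$.

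This minimal leaf is good. To see this, take $a_0=b_0=0$ and let $b_1\to0$, the other parameters being general. The quartic acquires one node, located at the cone point, with tangent cone $x(a_1y+b_2x)$. On the two branches, $x$ has orders $1$ and $2$, and $\eta$ has simple poles. So the limit differential on the normalisation has orders $1$ and $5$. The leaf is therefore obtained by a Devil's surgery with $(\kappa_1,\kappa_2)=(4,8)$.

\smallskip
By semicontinuity, the splittings of the first two leaves generically have $h^0(P)=1$. We have thus found three distinct non-hyperelliptic leaves for each of the three signatures. By Theorem \ref{AA} there is no other.
\end{proof}

\subsection{Proof of the Theorem}
We argue by induction on $g$. Genus one was treated in Section \ref{S:one}. For $g\geq2$ and $d\geq3$, the real rank is at least $2$. Hyperelliptic leaves are then arithmetic by Proposition \ref{hyp}. The leaves of case (a) are arithmetic by Proposition \ref{cubic2}. All the others are covered by Proposition \ref{main}, in view of Propositions \ref{list} and \ref{cubic3}. \qed

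\subsection{Proof of the Corollary}
By the Theorem, $\Gamma\cap\mathrm{SU}(V)$ is an irreducible arithmetic lattice in the product of the groups $\mathrm{SU}(V\otimes_{K_+}\mathbb R)$ over the places of $K_+$. None of these factors is compact, because $V$ is isotropic. If $k\in\{3,4,6\}$, there is a single factor, which gives (1).

Otherwise there are several factors, and the projection of the lattice to each of them is dense. Consider the period classes of the marked surfaces in one component of the preimage of $\F$ in Teichm\"uller space. They form a cone that is open, by (H1), and invariant under $\Gamma$. The group $\mathrm{SU}(p,q)$ is transitive on positive lines, so every $\Gamma$-orbit of positive lines is dense and meets this cone. The cone therefore contains every class of positive area. \qed

\end{document}
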